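\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title{Signed graphic matroids and algebraic classes on Prym varieties}
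\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the image of the integral cycle class map of a very general Prym variety in every fixed dimension and in every fixed codimension, once the genus is large. On a very general Prym variety of dimension $g\geq 4d$, the class of every $d$-dimensional subvariety is a multiple of $2^d$ times the minimal class. In codimension $k$, for $g\geq 16k^2+4k$, the corresponding multiple is the largest power of two dividing $k!$. Both bounds are attained. The obstruction comes from a diagram of tropical abelian varieties indexed by the subsets of a matroid.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complex principally polarized abelian variety (ppav) $(X,\Theta)$ of dimension $g$ carries the \emph{minimal classes} $\theta_k=[\Theta]^k/k!\in H^{2k}(X,\ZZ)$. These are primitive integral Hodge classes, and it is a classical problem to decide which of their multiples are classes of algebraic cycles. On a Jacobian, Poincar\'e's formula shows that every $\theta_k$ is algebraic. Engel, de Gaay Fortman, and Schreieder~\cite{EGFS} proved that on a very general ppav of dimension $g\geq 4$ only even multiples of $\theta_k$ are algebraic for $2\leq k\leq g-1$, which disproved the integral Hodge conjecture for abelian varieties. The prime $3$ was treated in~\cite{EGFS6}, and Engel and Schreieder~\cite{ES} showed that an algebraic multiple is divisible by every prime $p\leq (k+1)/2$.

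After Jacobians, the best understood ppavs are the Prym varieties of \'etale double covers $\tC\to C$. The Hodge classes of a very general Prym variety of dimension $g$ are the multiples of the $\theta_k$~\cite{BP}. Hence the image of its cycle class map in codimension $k$ is generated by $m_k(g)\theta_k$ for a positive integer $m_k(g)$, and the problem is to find this integer. The image $W_d$ of the symmetric power $\tC^{(d)}$ under the Abel--Prym map gives a cycle of class $2^d\theta_{g-d}$, so $m_k(g)$ is a power of two. By~\cite{EGFS}, it is equal to $2$ for $g=4,5$ and $2\leq k\leq g-1$, and specialization shows that it stays even for larger $g$. The lower bounds of~\cite{EGFS,EGFS6,ES} are squarefree, so they leave open whether $m_k(g)$ is ever larger than $2$.

Degenerations of Prym varieties are described by double covers of graphs. R\"ohrle and Zakharov~\cite{RZ} showed that the tropical Prym variety of such a cover is governed by Zaslavsky's \emph{signed graphic matroid}~\cite{Zas}: its lattice is spanned by cycles attached to the circuits of the matroid. Thus one matroid describes the tropical Prym varieties of a cover and of all its edge contractions at the same time.

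\medskip

In this paper we show that the way in which these tori fit together detects $m_k(g)$. Our first result concerns cycles of small dimension.

\begin{maintheorem}[Theorem~\ref{thm:dim}]\label{thm:A}
If $g\geq 4d$, then $m_{g-d}(g)=2^d$. In other words, every $d$-dimensional cycle on a very general Prym variety of dimension $g\geq 4d$ is homologous to an integer multiple of $W_d$.
\end{maintheorem}

In particular, $W_d$ has the least degree among all $d$-dimensional subvarieties. At the other end, the answer is different. We write $v_2$ for the $2$-adic valuation.

\begin{maintheorem}[Theorem~\ref{thm:codim}]\label{thm:B}
If $g\geq 16k^2+4k$, then $m_k(g)=2^{v_2(k!)}$. In other words, the algebraic classes of codimension $k$ on a very general Prym variety of dimension $g$ are generated by $\Theta^k$ and $W_{g-k}$.
\end{maintheorem}

We do not determine $m_k(g)$ between these two ranges, but we find its exponent up to a bounded factor.

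\begin{maintheorem}[Lemma~\ref{lem:upper} and Theorem~\ref{thm:dim}]\label{thm:C}
For all $0<k<g$, the number $m_k(g)$ is a power of two, and
\[
\min\big\{g-k,\ \lfloor k/2\rfloor,\ \lfloor g/4\rfloor\big\}\leq v_2\big(m_k(g)\big)\leq \min\big\{g-k,\ v_2(k!)\big\}.
\]
\end{maintheorem}

A multi-parameter degeneration of ppavs determines a diagram of real tori. In Section~\ref{sec:obstruction} we show that an algebraic multiple of a minimal class splits the cochain complex of this diagram in one degree, up to that multiple. The idea of obstructing algebraicity by a matroidal degeneration is due to~\cite{EGFS}, where the obstruction also appears as a formality property of a weight zero complex. That paper treats curves, regular matroids, and multiples prime to a given prime. We need to remove all three restrictions, and we give an independent proof. The finite cover of the base over which a cycle is defined is handled by Artin's vanishing theorem.

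In Section~\ref{sec:dim} we compute the obstruction for sums of copies of the graphic matroid of $K_5$. A single copy gives van Kampen's invariant~\cite{vK} and recovers the case $g=4$ of~\cite{EGFS}. In Section~\ref{sec:codim} we use a complete signed graph, whose matroid is not regular. There an algebraic cycle produces a symmetric polynomial with integer coefficients, and the involution of the cover forces it to have the cancellation property of Schur's $Q$-functions~\cite{Pra}.

\section{Setup and definitions}

We first collect the facts that we need about Prym varieties and degenerations, and then attach a diagram of tori to a double cover of graphs. All varieties are complex.

\subsection{Minimal classes on Prym varieties}

The upper bound in all three theorems is classical.

\begin{lemma}\label{lem:upper}
The number $m_k(g)$ divides both $k!$ and $2^{g-k}$.
\end{lemma}

\begin{proof}
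The class $k!\,\theta_k=[\Theta]^k$ is algebraic. The Abel--Prym curve has class $2\theta_{g-1}$ \cite[Chapter~12]{BL}, and its $d$-th Pontryagin power is $2^dd!\,\theta_{g-d}$. Hence the pushforward of $\tC^{(d)}$ has class $2^d\theta_{g-d}$.
\end{proof}

We call a ppav a \emph{limit of Pryms} if it lies in the closure of the Prym locus in $\mathcal{A}_g$. The locus where a given multiple of $\theta_k$ is algebraic is a countable union of closed subvarieties. Hence $m_k(g)\theta_k$ is algebraic on every limit of Pryms of dimension $g$.

\begin{lemma}\label{lem:limits}
The number $m_k(g)$ divides $m_k(g+1)$ and $m_{k+1}(g+1)$. Every product of principally polarized abelian fourfolds is a limit of Pryms.
\end{lemma}

\begin{proof}
Attaching an elliptic tail $E$ over which the cover is trivial shows that $P\times E$ is a limit of Pryms for every Prym variety $P$. Restricting to $P\times\{0\}$ and pushing forward to $P$ give the two divisibilities.

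A general principally polarized fourfold is the Prym variety of a double cover of a genus four curve branched at two points~\cite{FNS}. Glue $j$ such covers cyclically along their ramification points. The result is an admissible cover whose fixed points are exactly its nodes, and its Prym variety is a ppav and a limit of Pryms~\cite{Bea}. Normalization gives an isogeny to the product of the $j$ fourfolds. This isogeny respects the principal polarizations, so it is an isomorphism.
\end{proof}

\subsection{Degenerations}\label{subsec:deg}

Let $U$ be a lattice of rank $g$ and let $V=\Hom(U,\ZZ)$. Let $S$ be a set with $n$ elements, and let $(x_s)_{s\in S}$ be nonzero elements of $V$ that span $V_\QQ$. For $w\in\RR^S$ we view $Q_w=\sum w_sx_s^2$ as a linear map $U_\RR\to V_\RR$. It is invertible for $w$ in the open orthant $\Omega=\RR_{>0}^S$. For $I\subset S$ we set
\[
U^I=\{u\in U: x_s(u)=0\text{ for all }s\in I\},\qquad U_I=U/U^I,\qquad V_I=\Hom(U_I,\ZZ)\subset V.
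\]

\begin{definition}
A \emph{degeneration of type $(x_s)$} consists of the following data:
\begin{enumerate}
\item A smooth irreducible affine variety $B$, with regular functions $(t_s)_{s\in S}$ that form a coordinate system centered at a point $0\in B$.
\item A principally polarized abelian scheme $X$ over $B^*=\{\prod t_s\neq 0\}$, whose period matrix on a polydisc around $0$ is
\[
\tau(t)=\sum_{s\in S} d_s\frac{\log t_s}{2\pi i}\,x_s^2+(\text{holomorphic})
\]
for some positive integers $d_s$.
\end{enumerate}
\end{definition}

Over the punctured polydisc, $X_t$ is the quotient of $\Hom(U,\CC^*)$ by $U$. We denote by $\chi^u$ the character of this torus given by $u\in U$.

Mumford's construction compactifies $X$ over the polydisc as the quotient by $U$ of a toric variety, whose fan is supported on the set of points $(w,Q_w\varphi)$ with $w\geq 0$ and $\varphi\in U_\RR$ (see~\cite{Mum}, \cite[Chapter~VI]{FC}, and the survey~\cite{EGFSs}). We use only the following consequence.

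\begin{itemize}
\item[(M)] Let $Y\to B$ be a morphism from a smooth variety, such that the preimage $D$ of $B\setminus B^*$ is a simple normal crossing divisor. Let $Y\setminus D\to X$ be a morphism over $B$. Near a point over the polydisc at which $D=\{z_1\cdots z_r=0\}$, this morphism lifts to $\Hom(U,\CC^*)$, and each $\chi^u$ and each $t_s$ is a unit times a Laurent monomial in the $z_i$. The \emph{exponent vectors} $(w^i,p^i)\in\ZZ^S\times V$, defined by $w^i_s=d_s\ord_{z_i}t_s$ and $p^i(u)=\ord_{z_i}\chi^u$, satisfy $p^i\in V_I$, where $I$ is the support of $w^i$.
\end{itemize}

The period matrix identifies $X_t$ with $T\times T'$, where $T=U_\RR/U$ and $T'=V_\RR/V$. We say that $\alpha\in H^{2k}(X_t,\ZZ)$ is \emph{standard} if $X$ is given as a product of degenerations (possibly with one factor) and $\alpha$ is a rational polynomial in the theta classes of the factors. Put $d=g-k$. A standard class lies in $H^k(T)\otimes H^k(T')=\La^kV\otimes\La^kU$, so it defines an endomorphism $\alpha^\#$ of $\La^kV$. Its Poincar\'e dual lies in $\La^dU\otimes \La^dV$ and defines an endomorphism $\alpha_\#$ of $\La^dV$. For $\alpha=\theta_k$, both are plus or minus the identity.

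\subsection{The diagram of tori}\label{subsec:diagram}

For $I\subset S$ let $T_I=(U_I)_\RR/U_I$. This is the tropical limit of $X$ when only the $t_s$ with $s\in I$ tend to zero. An inclusion $I\subset I'$ gives a projection $T_{I'}\to T_I$. Hence
\[
I\longmapsto \calC(I)=C^*(T_I,\ZZ)\qquad\text{and}\qquad I\longmapsto \La^qV_I=H^q(T_I,\ZZ)
\]
are covariant functors on the poset $2^S$. We regard them as objects $\calC$ and $\La^qV_\bullet$ of the derived category $D(2^S)$ of such functors. If $\mathcal F$ takes values in bounded complexes of finitely generated free groups, then $\RHom(\mathcal F,\mathcal G)$ is computed by the total complex of
\begin{equation}\label{eq:rhom}
\prod_{I_0\subsetneq\cdots\subsetneq I_j}\Hom\big(\mathcal F(I_0),\mathcal G(I_j)\big).
\end{equation}

Besides singular cochains, we use two other models of $\calC$.
\begin{enumerate}
\item In the \emph{bar model}, $\calC^q(I)$ consists of the translation-invariant functions on the linear $q$-simplices with vertices in $U_I$.
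\item In the \emph{arrangement model}, $\calC^q(I)$ is generated by the cooriented cells of codimension $q$ of the arrangement $\{x_s\in\ZZ\}_{s\in I}$ in $T_I$. The transition maps take preimages.
\end{enumerate}
Restriction gives a natural quasi-isomorphism from singular cochains to the bar model. Intersecting generically translated cells with linear simplices gives one from the arrangement model to the bar model.

\subsection{The diagram of a double cover}\label{subsec:cover}

Let $N\geq 2$. Let $\tG$ be the graph with vertices $o,\pm1,\ldots,\pm N$, in which any two distinct vertices are adjacent unless they are opposite. The involution $\iota(v)=-v$, $\iota(o)=o$ defines a double cover $\pi:\tG\to G$ with the single dilated vertex $o$. The set $S=E(G)$ has $N^2$ elements. We fix an oriented lift $\widetilde e$ of each $e\in S$.

Let $L\cong\ZZ^N$ be the group generated by symbols $[v]$, for $v$ a vertex of $\tG$, with the relations $[-v]=-[v]$ and $[o]=0$. Let $y_e\in L$ be the class of $\partial\widetilde e$. The $y_e$ generate $L$ and represent the signed graphic matroid of $\pi$. Following~\cite{RZ}, we write an element of $\Ker\big(\pi_*:H_1(\tG)\to H_1(G)\big)$ as $\sum u(e)(\widetilde e-\iota\widetilde e)$, so that
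\[
U=\Ker\pi_*=\Big\{u\in\ZZ^S:\sum u(e)y_e=0\Big\},\qquad x_e(u)=u(e).
\]
By~\cite[Section~4]{RZ}, the tropical Prym variety is given by the lattice $U$ with the form $2Q_w$, and $U$ is spanned by the fundamental cycles of the circuits of the matroid. The edges not incident to $o$ form a basis of index one of the dual matroid. Its fundamental cycles are the elements $(1-\iota)\gamma$, where $\gamma$ is a triangle through $o$, and they give a basis of $U$ \cite[Section~4.6]{RZ}. In particular,
\[
U=(1-\iota)H_1(\tG,\ZZ),\qquad \operatorname{rk}U=N(N-1).
\]
The sublattice $U^I$ consists of the cycles that avoid $I$, and $T_I$ is the torus obtained by contracting the edges outside $I$.

\begin{proposition}\label{prop:family}
There is a degeneration of type $(x_e)_{e\in S}$ whose fibers are limits of Pryms of dimension $N(N-1)$.
\end{proposition}

\begin{proof}
Take a cover of nodal curves with rational components, glued according to $\pi$. Over $o$ it is a double cover with two ramification points, which we glue to each other. This is an admissible cover. An \'etale chart of the moduli stack at this point has coordinates that include the smoothing parameters $t_e$ for $e\in S$. Let $B$ be a small affine neighborhood in the subvariety where the other coordinates vanish. The Prym varieties over $B^*$ are ppavs and limits of Pryms~\cite{Bea}. By~\cite{ABH} and~\cite[Section~4]{CGHL}, the lattice of the degeneration is $(1-\iota)H_1(\tG,\ZZ)=U$, and the logarithm of the monodromy around $t_e=0$ is $x_e^2$. The nilpotent orbit theorem gives the required form of the period matrix.
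\end{proof}

\section{The tropical obstruction to algebraicity}\label{sec:obstruction}

This section relates algebraic cycles to the diagram of tori. We place no unimodularity condition on the $x_s$.

\begin{theorem}\label{thm:obstruction}
Let $X$ be a degeneration of type $(x_s)$, let $0<k<g$, and let $d=g-k$. Suppose that a standard class $\alpha$ of degree $2k$ is algebraic on the very general fiber. Then there are morphisms
\[
\phi:\La^kV_\bullet[-k]\longrightarrow\calC\qquad\text{and}\qquad\psi:\calC\longrightarrow\La^dV_\bullet[-d]
\]
in $D(2^S)$ whose effect on cohomology at $I=S$ is $\pm\alpha^\#$ and $\pm\alpha_\#$, respectively.
\end{theorem}

We first tropicalize the cycle, then study the result near the faces of $\Omega$, and finally define $\phi$ and $\psi$ by intersection numbers.

\subsection{Tropicalizing a cycle}

Spreading out gives a finite surjective map $f:B'\to B^*$, with $B'$ normal and irreducible, and a cycle $Z$ on $X\times_{B^*}B'$ whose general fiber has class $\alpha$. Pushing $Z$ forward to $X$ would multiply $\alpha$ by $\deg f$. The next lemma avoids this loss. We write $[h]\in H^1$ for the class of an invertible function $h$, and we define the trace $f_*\ZZ\to\ZZ$ by weighting each point of a fiber by its local degree.

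\begin{lemma}\label{lem:beta}
There is a class $\beta\in H^n(B',\ZZ)$ whose trace is $\prod_{s\in S}[t_s]$. It satisfies $\beta\cup[t_s]=0$ for all $s$.
\end{lemma}

\begin{proof}
By Artin's theorem, a constructible sheaf of abelian groups on an affine variety has no cohomology in degrees above the dimension (see~\cite{Nori}). The kernel of the trace therefore has no $H^{n+1}$. The cokernel is supported on the branch locus, so it has no $H^n$. Hence the trace is surjective on $H^n$. The last claim holds because $H^{n+1}(B',\ZZ)=0$.
\end{proof}

The lattice $U$ acts on $\RR^S\times V_\RR$ by $(w,p)\mapsto(w,p+Q_wu)$. For a cone $\sigma$ in this space, we denote by $\sigma^v\subset V_\RR$ the intersection of its span with $0\times V_\RR$. We call a compact semialgebraic chain in $\Omega\times V_\RR$ \emph{generic} if its cells and their faces are transverse to all rational linear subspaces.

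\begin{proposition}\label{prop:trop}
There is a $U$-invariant collection $\Sigma$ of oriented rational cones of dimension $n+d$, with finitely many orbits and with $U$-invariant weights $\omega_\sigma\in\La^dV$, that has the following properties.
\begin{enumerate}
\item Each cone is generated by vectors $(w,p)$ with $w\geq 0$ and $p\in V_I$, where $I$ is the support of $w$.
\item We have $\omega_\sigma\in\La^d\sigma^v$.
\item The intersection number $c\cdot\Sigma=\sum_\sigma(c\cdot\sigma)\,\omega_\sigma$ vanishes for every generic $k$-cycle $c$ in $\Omega\times V_\RR$.
\item For generic $w$, the slice of $\Sigma$ over $w$ is a $d$-cycle on $V_\RR/Q_wU\cong T$ with coefficients in $\La^dV$. Its class is $\pm\alpha_\#$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y^\circ$ be the disjoint union of resolutions of the components of $Z$, and let $[Y^\circ]$ be its fundamental class, taken with the multiplicities of $Z$. Extend $Y^\circ$ to a smooth variety $Y$ that is proper over $B$ and has simple normal crossing boundary. It has dimension $n+d$. Over the punctured polydisc, let $\widehat Y\to Y^\circ$ be the $U$-cover on which the $\chi^u$ are defined, and set
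\[
\Log=\big(-d_s\log|t_s|,\ -\log|\chi|\big):\widehat Y\longrightarrow\RR^S\times V_\RR.
\]
This map is proper over the region where all $w_s$ are large.

For $\mu=u_1\wedge\cdots\wedge u_d\in\La^dU$, let
\[
\beta_\mu=\beta\cup[\chi^{u_1}]\cup\cdots\cup[\chi^{u_d}]\in H^{n+d}(\widehat Y,\ZZ).
\]
A deck transformation changes $[\chi^u]$ by a combination of the $[t_s]$, so $\beta_\mu$ is $U$-invariant by Lemma~\ref{lem:beta}. Let $\xi_\mu=\Log_*(\beta_\mu\cap[\widehat Y])$. This is a Borel--Moore class of dimension $n+d$ on the image of $\Log$.

Cover the part of $Y$ over a closed polydisc by finitely many charts as in (M), and lift them to $\widehat Y$. On each chart we have
\[
\Log=\sum_i(-\log|z_i|)\,(w^i,p^i)+O(1).
\]
Let $\Sigma$ consist of those cones spanned by the $(w^i,p^i)$ that have dimension $n+d$. Such a cone $\sigma$ comes from a zero-dimensional stratum, and we index the cones by these strata. Let $\mathbb T_\sigma$ be a small compact torus $\{|z_i|=\epsilon\}$ around the stratum. We define $\omega_\sigma(\mu)$ to be the value of $\beta_\mu$ on $\mathbb T_\sigma$, times the multiplicity of the component. Property (1) follows from (M).

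Let $c$ be a generic $k$-chain, and let $\ell c$ be its dilation by a large number $\ell$. The number of charts whose images can meet $\ell c$ is bounded independently of $\ell$. The chain $c$ misses all cones of smaller dimension, and $\partial c$ misses all cones. Hence $\partial(\ell c)$ misses the image of $\Log$, and $\Log^{-1}(\ell c)$ lies deep inside the charts at the strata that index $\Sigma$. There $\Log$ is within bounded distance of a trivial fibration with fiber $\mathbb T_\sigma$. Therefore, up to a universal sign,
\begin{equation}\label{eq:amoeba}
(c\cdot\Sigma)(\mu)=\ell c\cdot\xi_\mu\qquad\text{for }\ell\gg0.
\end{equation}
Every $k$-cycle in the convex set $\Omega\times V_\RR$ is a boundary, so (3) follows.

Suppose that $u\in U$ vanishes on $\sigma^v$. On the span of $\sigma$, the function $p(u)$ is then a rational combination of the $w_s$. Thus on $\mathbb T_\sigma$ the class $[\chi^u]$ is a rational combination of the $[t_s]$, and $\beta\cup[\chi^u]$ vanishes there. So the contraction of $\omega_\sigma$ with $u$ is zero, which proves (2).

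Finally, let $w$ have linearly independent coordinates over $\QQ$. Any given nonzero holomorphic function near $0\in B$ has a dominant monomial on the compact torus $\mathbb T\subset B^*$ lying over $\ell w$, when $\ell$ is large. So we may assume that $f$ is unramified over $\mathbb T$, and that $Y^\circ\to B'$ is smooth over $f^{-1}(\mathbb T)$. The preimage $f^{-1}(\mathbb T)$ is a disjoint union of tori. On the $a$-th of them, $\beta$ is Poincar\'e dual to $n_a$ times a point $b_a$. The sum of the $n_a$ is the value of the trace of $\beta$ on $\mathbb T$, so it is $\pm1$. The slice of $\xi_\mu$ over $\ell w$ is therefore obtained from $\sum n_a[Z_{b_a}]$ by capping with $\mu\in H^d(T')$ and projecting to the first factor of $T\times T'$. Each $Z_{b_a}$ has class $\alpha$. Applying~\eqref{eq:amoeba} to lifts of $k$-cycles on $T$, we obtain (4).
\end{proof}

\subsection{Behavior near the faces}

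From now on we identify $\Omega\times U_\RR$ with $\Omega\times V_\RR$ by $(w,\varphi)\mapsto(w,Q_w\varphi)$, so that $U$ acts by translations. Fix $w^0\in\Omega$ and $\delta\in U_\RR$ whose $n+g$ coordinates are algebraically independent over $\QQ$. For a flag $F=(I_0\subsetneq\cdots\subsetneq I_j)$ with $I_0\neq\emptyset$ and a positive integer $R$, let $\Delta_F(R)\subset\Omega$ be the simplex with vertices $w^0+R\,\mathbf 1_{I_i}$.

\begin{lemma}\label{lem:faces}
The cones of $\Sigma$ have the following properties.
\begin{enumerate}
\item If $K\subset U_\RR$ is compact, then $\Omega\times K$ meets only finitely many cones.
\item Fix $\sigma\in\Sigma$ and a flag $F$, and let $\rho_i$ be the rank of the map $\sigma^v\to(V/V_{I_i})_\RR$. There are semialgebraic sets $\mathcal L_i\subset(U_{I_i})_\RR$, defined over $\QQ$ and of dimension at most $j+d-\rho_i$, such that the following holds. If $(w_R,\varphi_R)\in\sigma$ with $w_R\in\Delta_F(R)$, and $\varphi_R\to\varphi$ along a sequence $R\to\infty$, then the image of $\varphi$ lies in $\mathcal L_i$ for some $i$.
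\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:trop}(1), the points of a cone have the form $(w,\sum w_s\zeta_sx_s)$ with the $\zeta_s$ bounded. The corresponding $\varphi$ is the least squares solution of the system $x_s(\varphi)=\zeta_s$ with weights $w_s$. By Cramer's rule and the Cauchy--Binet formula, it is a convex combination of the solutions of the nonsingular square subsystems. So $\varphi$ is bounded on each cone. Since there are finitely many orbits, (1) follows.

For (2), let $\Pi\subset\RR^S$ be the span of the $\mathbf 1_{I_i}$, and let $M=\operatorname{span}(\sigma)\cap(\Pi\times V_\RR)$. We may assume that $\sigma$ meets $(w^0+\Pi)\times V_\RR$. As $w^0$ lies in no proper rational subspace, the two spaces defining $M$ are then transverse, so $\dim M=j+1+d$. Since $M$ contains $\sigma^v$, the subspace $M_i=\{(w,p)\in M:p\in(V_{I_i})_\RR\}$ has dimension at most $j+1+d-\rho_i$.

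After passing to a subsequence, $w_R/R$ converges to a point $w$ of the simplex with vertices $\mathbf 1_{I_i}$. Its support is one of the $I_i$, and $(w,Q_w\varphi)\in M_i$. The pairs $(w,p)\in M_i$ with $w$ in this simplex and of support $I_i$ form a set of dimension at most $j+d-\rho_i$. For such $w$, the form $Q_w$ is nondegenerate on $U_{I_i}$. We let $\mathcal L_i$ be the image of this set under $(w,p)\mapsto Q_w^{-1}p$.
\end{proof}

Let $\tau$ be an oriented rational polytope, or a linear simplex with rational vertices, of dimension $k-j$ in $U_\RR$. By Sard's theorem and the choice of $(w^0,\delta)$, the chain $\Delta_F(R)\times(\delta+\tau)$ is generic for every $R$. Its intersection number with $\Sigma$ depends semialgebraically on $R$, by Lemma~\ref{lem:faces}(1), and so it is eventually constant. We denote the eventual value by
\[
\langle F,\tau\rangle\in\La^dV.
\]
It does not change when $\tau$ is translated by an element of $U$. For $\tau$ of dimension $k-j+1$, Proposition~\ref{prop:trop}(3) gives
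\begin{equation}\label{eq:stokes}
\sum_{i=0}^j(-1)^i\langle F\setminus I_i,\tau\rangle+(-1)^j\langle F,\partial\tau\rangle=0,
\end{equation}
where the first sum is absent if $j=0$.

If a cone $\sigma$ contributes to $\langle F,\tau\rangle$ for arbitrarily large $R$, then by Lemma~\ref{lem:faces}(2) the image of $\delta+\tau$ meets some $\mathcal L_i$. We will rule this out by counting dimensions, using the fact that $\delta$ is generic over $\QQ$.

\subsection{Construction of the two morphisms}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
We construct cocycles in the complex~\eqref{eq:rhom}. Their components with $I_0=\emptyset$ are zero, and the cocycle conditions for such flags are vacuous.

For $\phi$ we use the bar model. Fix an isomorphism $\La^gV\cong\ZZ$. For $\nu\in\La^kV_{I_0}$ and a linear simplex $\tau$ of dimension $q=k-j$ with vertices in $U$, set
\[
\phi_F(\nu)(\tau)=\langle F,\tau\rangle\wedge\nu\in\ZZ.
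\]
We claim that this number is zero if the image of $\tau$ in $(U_{I_j})_\RR$ has dimension less than $q$. Indeed, if $\omega_\sigma\wedge\nu\neq0$, then $\sigma^v+(V_{I_0})_\RR=V_\RR$ by Proposition~\ref{prop:trop}(2). Hence $\rho_i=g-\operatorname{rk}V_{I_i}$ for all $i$, and $\mathcal L_i$ has codimension at least $q$ in $(U_{I_i})_\RR$. The image of $\delta+\tau$ there has dimension less than $q$, so it misses $\mathcal L_i$. This proves the claim.

Now suppose that the corresponding vertices of $\tau$ and $\tau'$ have the same images in $U_{I_j}$. Apply~\eqref{eq:stokes} to the standard triangulated prism between $\tau$ and $\tau'$. The $(q+1)$-simplices of the prism have images of dimension at most $q$, and the $q$-simplices on its sides have images of dimension at most $q-1$. By the claim, none of these contribute, so $\phi_F(\nu)(\tau)=\phi_F(\nu)(\tau')$. Thus $\phi_F$ is a homomorphism $\La^kV_{I_0}\to\calC^{k-j}(I_j)$. By~\eqref{eq:stokes}, the $\phi_F$ form a cocycle.

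For $\psi$ we use the arrangement model. Let $c\in\calC^{d+j}(I_0)$ be a cell. Its preimage in $T$ is a sum of cells of dimension $k-j$, which we lift to a chain $\widetilde c$ of polytopes in $U_\RR$. Set
\[
\psi_F(c)=\langle F,\widetilde c\,\rangle\in\La^dV.
\]
If $\omega_\sigma\notin\La^dV_{I_j}$, then $\sigma^v\not\subset(V_{I_j})_\RR$, so $\rho_i\geq1$ for all $i$. The images of the $\mathcal L_i$ in $(U_{I_0})_\RR$ then have dimension less than $d+j$. They miss the translate by $\delta$ of any cell of codimension $d+j$, so $\sigma$ does not contribute. Hence $\psi_F(c)\in\La^dV_{I_j}$, and by~\eqref{eq:stokes} the $\psi_F$ form a cocycle.

For the flag consisting of $S$ alone, both constructions intersect with the slice of $\Sigma$ over a generic point. The statement on cohomology therefore follows from Proposition~\ref{prop:trop}(4).
\end{proof}

\section{Cycles of small dimension}\label{sec:dim}

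In this section we apply the morphism $\psi$. We first treat the graphic matroid of $K_5$, and then show that the obstruction is multiplicative in direct sums.

\subsection{The matroid of $K_5$}

Let $U=\ZZ^5/\ZZ(1,\ldots,1)$, let $S$ be the set of edges of $K_5$, and let $x_{ab}=z_a-z_b$, where the $z_a$ are the coordinates on $\ZZ^5$. The $x_{ab}^2$ generate the principal cone. A degeneration of this type is given by a neighborhood of the corresponding point in a toroidal compactification of $\mathcal A_4$ with level structure (see also~\cite[Proposition~4.10]{EGFSs}).

\begin{proposition}\label{prop:K5}
Every morphism $\calC\to V_\bullet[-1]$ acts on $H^1(T)=V$ as multiplication by an even integer.
\end{proposition}

\begin{proof}
The induced endomorphism of $V$ preserves each line $\ZZ x_{ab}$, so it is multiplication by an integer $m$. Dualizing, we represent the morphism by a cocycle with components $\psi_F:U_{I_j}\to C_{j+1}(T_{I_0})$, where $C_*$ denotes normalized singular chains.

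For a nonempty proper subset $A\subset\{1,\ldots,5\}$, let $I(A)$ be the set of edges that do not join $A$ to its complement. The element $\mathbf 1_A\in U$ maps to zero in $U_{I(A)}$. Put $c=\psi_{S}$ and $h_A=\pm\psi_{I(A)\subset S}(\mathbf 1_A)$. With the appropriate sign, the pair $(c,h)$ has the following properties:
\begin{enumerate}
\item $c$ is a homomorphism from $U$ to the group of $1$-cycles on $T$.
\item $h_A$ is a $2$-chain on $T_{I(A)}$ whose boundary is the image of $c(\mathbf 1_A)$, and $h_{A^c}=-h_A$.
\end{enumerate}

Consider any pair with these properties. There are $15$ partitions of $\{1,\ldots,5\}$ into sets $A_1,A_2,A_3$ of sizes $1,2,2$. Each gives a set $I=\{ab,a'b'\}$ of two disjoint edges, and $T_I$ is a $2$-torus with coordinates $x_{ab}$ and $x_{a'b'}$. Since $\sum\mathbf 1_{A_i}=0$ in $U$, the image of $h_{A_1}+h_{A_2}+h_{A_3}$ in $T_I$ is a cycle. Let $\kappa(c,h)\in\ZZ/2$ be the sum of the degrees of these $15$ cycles.

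For the pair coming from $\psi$, the cocycle condition for the flag $I\subset I(A_i)\subset S$ shows that $h_{A_i}$ differs from $\pm\psi_{I\subset S}(\mathbf 1_{A_i})$ by a boundary. So each of the $15$ cycles is a boundary, and $\kappa=0$.

We next show that $\kappa$ depends only on the homomorphism $U\to H_1(T)$ induced by $c$. If $c$ is changed by $\partial\circ b$ for a homomorphism $b:U\to C_2(T)$, we may change each $h_A$ by $b(\mathbf 1_A)$, and this preserves all $15$ cycles. Changing one $h_A$ by a cycle affects three of the degrees. Their sum is unchanged modulo two, because of the identities
\[
x_{12}\wedge x_{34}+x_{13}\wedge x_{24}+x_{14}\wedge x_{23}\equiv0\pmod 2,\qquad x_{12}\wedge(x_{34}+x_{45}+x_{53})=0,
\]
which apply to $A=\{5\}$ and $A=\{1,2\}$, respectively. As $\kappa$ is additive, it remains to find one pair that induces the identity and has $\kappa=1$.

Set $z_5=0$, so that $T=\RR^4/\ZZ^4$, and let $c(e_a)$ be the $a$-th coordinate loop. For $A\subset\{1,\ldots,4\}$, consider the closed polygon in $\RR^4$ that takes the steps $e_a$, $a\in A$, in increasing order and returns along the diagonal. The diagonal becomes constant in $T_{I(A)}$, so a filling of the polygon defines $h_A$. Its area bivector is $\frac12\sum e_a\wedge e_b$, summed over the pairs $a<b$ in $A$.

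Given a partition, let $A$ and $A'$ be the two parts that do not contain $5$. The area bivector of $h_A+h_{A'}-h_{A\cup A'}$ is
\[
-\tfrac12\sum_{a\in A,\ b\in A'}\sgn(b-a)\,e_a\wedge e_b.
\]
If $5$ lies in a part $\{a,5\}$, then $x_{a5}$ vanishes on this bivector and the degree is zero. If $\{5\}$ is a part, the degree is $\pm1$ for $\{A,A'\}=\{\{1,3\},\{2,4\}\}$ and zero in the other two cases. Hence $\kappa=1$ for this pair, and $m$ is even.
\end{proof}

\subsection{Direct sums}

We can now prove Theorem~\ref{thm:A} and the lower bound in Theorem~\ref{thm:C}.

\begin{theorem}\label{thm:dim}
If $j\leq\min\{g-k,\,k/2,\,g/4\}$, then $2^j$ divides $m_k(g)$. In particular, $m_{g-d}(g)=2^d$ for $g\geq4d$.
\end{theorem}

\begin{proof}
We may assume that $j\geq 1$. The inequalities allow us to choose $k'$ with $2j\leq k'\leq3j$ and $0\leq k-k'\leq g-4j$. By Lemma~\ref{lem:limits}, the number $m=m_{k'}(4j)$ divides $m_k(g)$.

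Let $X=X_1\times\cdots\times X_j$ be the product of $j$ degenerations of type $K_5$, over the product of their bases. Its fibers are limits of Pryms by Lemma~\ref{lem:limits}. Hence the standard class
\[
\alpha=m\,\theta_{k'}\cdot[\Theta_1]\cdots[\Theta_{3j-k'}]
\]
of dimension $j$ is algebraic. On a fourfold we have $\theta_2\cdot[\Theta]=3\theta_3$. So the K\"unneth component of $\alpha$ in $H_2(X_1)\otimes\cdots\otimes H_2(X_j)$ is $3^{3j-k'}m$ times the product of the minimal curve classes.

Let $\calC$ and $V_\bullet$ denote the objects attached to one copy of $K_5$, in the arrangement model. The cochain complex of the product diagram is $\calC^{\boxtimes j}$, and $V_\bullet^{\boxtimes j}$ is a direct summand of the $j$-th exterior power of its first cohomology. Theorem~\ref{thm:obstruction} therefore gives a morphism
\[
\psi:\calC^{\boxtimes j}\longrightarrow V_\bullet^{\boxtimes j}[-j]
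\]
that acts on $V^{\otimes j}$ as multiplication by $\pm3^{3j-k'}m$.

The complex $E=\RHom(\calC,V_\bullet)$ is a bounded complex of finitely generated free groups, and by the Eilenberg--Zilber theorem $\psi$ is a class in $H^j(E^{\otimes j})$. Choose a cocycle on $T$ representing an element $x\in V$, and choose $u\in U$ with $x(u)=1$. Evaluating at $I=S$ on this cocycle and pairing with $u$ gives a chain map $\epsilon:E\to\ZZ[-1]$. We have $\epsilon^{\otimes j}(\psi)=\pm3^{3j-k'}m$.

By Proposition~\ref{prop:K5}, $\epsilon$ takes even values on $H^1(E)$, and it vanishes in all other degrees. By the K\"unneth formula, $H^j(E^{\otimes j})$ is generated modulo torsion by products of classes in $H^*(E)$. Hence $\epsilon^{\otimes j}$ takes values in $2^j\ZZ$, and $2^j$ divides $m$.

The last statement follows by taking $j=d$ and using Lemma~\ref{lem:upper}.
\end{proof}

\section{Cycles of small codimension}\label{sec:codim}

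In this section we apply the morphism $\phi$ to the double cover $\tG\to G$ of Section~\ref{subsec:cover}. We fix $k\geq2$ and take $N=4k+1$, so that $U$ has rank $16k^2+4k$. Let $m=m_k(16k^2+4k)$. By Proposition~\ref{prop:family} and Theorem~\ref{thm:obstruction}, there is a morphism
\[
\phi:\La^kV_\bullet[-k]\longrightarrow\calC
\]
that acts on $\La^kV$ as multiplication by $\pm m$. We restrict $\phi$ to a space of $k$ points moving on $\tG$ and extract a polynomial from it.

\subsection{Clusters}

A \emph{cluster} is a nonempty subset of $\{\pm1,\ldots,\pm N\}$ that contains no pair of opposite vertices. Its \emph{support} is the set of absolute values of its elements. The clusters are the simplices of the boundary of a cross-polytope. The $k$-tuples $c=(c_1,\ldots,c_k)$ of clusters with disjoint supports are the cells of a regular cell complex $\calQ$, each cell being a product of simplices. We order the cells by reverse inclusion.

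To a cell $c$ we attach three \emph{systems} of clusters:
\[
\mathsf A=(c_1,\ldots,c_k),\qquad \mathsf B=\big(c_1,\ldots,c_{k-2},\,c_{k-1}\cup(-c_k)\big),\qquad \mathsf C=(c_1,\ldots,c_{k-2}).
\]
Fix one of these systems, and let $r$ be its number of clusters. Let $I(c)\subset S$ be the set of edges that do not have a lift joining two vertices of one cluster of the system. Passing to a face of $c$ enlarges $I(c)$, so $c\mapsto I(c)$ is a map of posets $\calQ\to2^S$.

We regard $L^*=\Hom(L,\ZZ)$ as the group of odd functions on the vertices of $\tG$. Let $A(c)\subset L^*$ be the subgroup of functions that are constant on each cluster of the system. There is a complex
\[
A(c)\xrightarrow{\ \partial\ }\ZZ^{I(c)}\longrightarrow V_{I(c)},\qquad \partial b=\sum_e b(y_e)\,e,\qquad e\longmapsto x_e.
\]
Let $\calK(c)$ be the degree $k$ part of the Koszul complex of $\partial$. Its term in homological degree $k-i$ is $\Gamma^{k-i}A(c)\otimes\La^i\ZZ^{I(c)}$, where $\Gamma$ denotes divided powers. It comes with natural maps
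\[
\calK(c)\longrightarrow\La^kV_{I(c)}\qquad\text{and}\qquad\calK(c)\longrightarrow\Gamma^k(\ZZ^r)[k].
\]
The second is induced by the map $A(c)\to\ZZ^r$ that records the values on the clusters.

For a functor $\mathcal F$ on $\calQ$, we write $H_*(\calQ;\mathcal F)$ for the homology of its homotopy colimit. It is computed by the cellular complex $\bigoplus_c\mathcal F(c)$.

\begin{lemma}\label{lem:stable}
For each of the three systems, the induced map $H_k(\calQ;\calK)\to\Gamma^k(\ZZ^r)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $P\subset\{1,\ldots,N\}$ and $J\subset S$ satisfy $|P|+|J|\leq k$. Let $\calQ(P,J)$ be the subcomplex of cells $c$ such that $J\subset I(c)$ and no cluster of the system has support meeting $P$. We claim that $\calQ(P,J)$ has no reduced homology in degrees at most $k$. This is a variant of the connectivity of deleted products~\cite{BSS}.

We choose $c_1,\ldots,c_k$ one at a time. Suppose that $(c_1,\ldots,c_{l-1})$ is a cell of dimension $p$. At least
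\[
N-2k-(k-1+p)=k+2-p
\]
indices are not used by this cell, do not lie in $P$, and are not endpoints of edges of $J$. These indices may be added to $c_l$ with arbitrary signs. So for $p\leq k+1$, the complex of allowed $c_l$ is a join with a sphere of dimension at least $k+1-p$, and it has no reduced homology in degrees at most $k-p$. Filtering by $p$ shows that the projection forgetting $c_l$ is injective on homology in degrees at most $k$. The claim follows by induction on $l$. For $\calQ$ itself, the same count gives vanishing in degrees at most $k+1$.

Let $\calK'$ be the degree $k$ Koszul complex of the map $(\partial,0):L^*\oplus\ZZ^r\to\ZZ^S$, viewed as a constant functor. The inclusions $A(c)\to L^*\oplus\ZZ^r$ and $\ZZ^{I(c)}\to\ZZ^S$ give a map $\calK\to\calK'$. The map $A(c)\to\ZZ^r$ is surjective, and its kernel has a basis indexed by the indices outside the supports of the clusters.

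Filter $\calK$ and $\calK'$ by homological degree and then by degree in $\ZZ^r$. The graded pieces have monomial bases. On each monomial, the map is the inclusion of the constant functor on some $\calQ(P,J)$ into the constant functor on $\calQ$, shifted by a nonnegative degree. By the claim, the cone of $\calK\to\calK'$ has no homology over $\calQ$ in degrees at most $k+1$. Hence $H_k(\calQ;\calK)=H_k(\calQ;\calK')$.

The map $\partial:L^*\to\ZZ^S$ is injective with cokernel $V$. Therefore
\[
\calK'\simeq\bigoplus_i\La^iV\otimes\Gamma^{k-i}(\ZZ^r)[k-i],
\]
and only the term $i=0$ contributes to $H_k(\calQ;\calK')$.
\end{proof}

\subsection{The polynomial of a cycle}

The lattice $U_I$ is the image of $U$ in $\ZZ^I$, and the natural inclusion $T_I\subset\RR^I/U_I$ is a homotopy equivalence. We may therefore take $\calC(I)$ to be the singular cochain complex of $\RR^I/U_I$.

Since $\ZZ^S/U=L$, there is a combinatorial Abel--Prym map $\tG\to\RR^S/U$. It sends a vertex $v$ to $[v]$, and sends $\widetilde e$ and $\iota\widetilde e$ to unit segments in the directions $e$ and $-e$. After projection to $\RR^{I(c)}/U_{I(c)}$, all vertices of a cluster of the system have the same image. Thus the following points are well defined and compatible with passing to faces:
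\[
z(c)=[c_1]+\cdots+[c_k]\ \text{ for }\mathsf A,\qquad z(c)=[c_1]+\cdots+[c_{k-2}]\ \text{ for }\mathsf B\text{ and }\mathsf C.
\]
Evaluation at $z(c)$ is a natural map $\calC(I(c))\to\ZZ$. Composing with $\phi$, we get a morphism $\calK\to\La^kV_{I(\cdot)}\to\ZZ[k]$ over $\calQ$, and hence a homomorphism $H_k(\calQ;\calK)\to\ZZ$.

By Lemma~\ref{lem:stable}, this homomorphism is a linear form on $\Gamma^k(\ZZ^r)$. In other words, it is a homogeneous polynomial of degree $k$ in $r$ variables with integer coefficients. We denote the three polynomials by $\Phi_{\mathsf A}$, $\Phi_{\mathsf B}$, and $\Phi_{\mathsf C}$, and we write $\Phi=\Phi_{\mathsf A}$.

\begin{proposition}\label{prop:poly}
The polynomial $\Phi\in\ZZ[a_1,\ldots,a_k]$ has the following properties.
\begin{enumerate}
\item It is symmetric.
\item The polynomial $\Phi(a_1,\ldots,a_{k-2},t,-t)$ does not depend on $t$.
\item The coefficient of $a_1\cdots a_k$ in $\Phi$ is $\pm m$.
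\end{enumerate}
\end{proposition}

\begin{proof}
For the system $\mathsf A$, permuting the clusters preserves $I(c)$, $\calK(c)$, and $z(c)$, and permutes the coordinates of $\ZZ^k$. This proves (1).

We have $I_{\mathsf B}(c)\subset I_{\mathsf A}(c)\subset I_{\mathsf C}(c)$, and there are corresponding inclusions of the complexes $\calK$. The point $z_{\mathsf C}(c)$ projects to $z_{\mathsf B}(c)$. So does $z_{\mathsf A}(c)$, because $c_{k-1}$ and $-c_k$ lie in one cluster of $\mathsf B$, so that $[c_{k-1}]+[c_k]$ projects to zero. A function with value $t$ on that cluster has the values $t$ and $-t$ on $c_{k-1}$ and $c_k$. By naturality,
\[
\Phi_{\mathsf A}(a_1,\ldots,a_{k-2},t,-t)=\Phi_{\mathsf B}(a_1,\ldots,a_{k-2},t)=\Phi_{\mathsf C}(a_1,\ldots,a_{k-2}).
\]
This proves (2).

For (3), choose $k$ disjoint triangles of $\tG$ with positive vertices. Let $v_0,v_1,v_2$ be the vertices of the $i$-th triangle, labeled so that the chosen lift of an edge $e_i\in S$ runs from $v_0$ to $v_1$. Let $b_i$ be the odd function with $b_i(v_1)=1$ that vanishes away from $\pm v_1$. The element $e_i-\partial b_i\in\ZZ^S$ does not involve $e_i$. The chain
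\[
\zeta_i=[v_0v_1]\otimes(e_i-\partial b_i)+[v_1v_2]\otimes e_i+[v_2v_0]\otimes e_i+\big([v_1]-[v_0]\big)\otimes b_i
\]
is a cycle for the total differential, where the brackets now denote simplices. The function $b_i$ vanishes on the other triangles, and $\partial b_i$ involves none of their edges. Hence the product $\zeta=\zeta_1\times\cdots\times\zeta_k$ is a cycle with coefficients in $\calK$. It is supported on the $k$-torus $\calQ'\subset\calQ$ given by the product of the boundaries of the triangles. Its image in $\Gamma^k(\ZZ^k)$ is, up to sign, the product of the basis vectors. So its value is, up to sign, the coefficient of $a_1\cdots a_k$.

We now compute this value directly. For a cell $c$ of $\calQ'$, the complement of $I(c)$ is a set of disjoint edges and contains no circuit. Thus $U_{I(c)}=U$, and the inclusion $I(c)\subset S$ identifies $\phi$ over $\calQ'$ with its constant value at $S$. The image of $\zeta$ in $H_k(\calQ';\La^kV)$ is $\pm[\calQ']\otimes x_{e_1}\wedge\cdots\wedge x_{e_k}$.

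The sum of the Abel--Prym maps is a map $\calQ'\to\RR^S/U$, and on each cell $c$ it projects to the constant $z(c)$. So evaluation at $z$ is identified with pullback along this map. The $i$-th circle of $\calQ'$ maps to the fundamental cycle $\gamma_i\in U$ of the $i$-th triangle. The value on $\zeta$ is therefore $\pm m\det\big(x_{e_i}(\gamma_l)\big)=\pm m$.
\end{proof}

\subsection{Divisibility}

The remaining step is a computation in the ring of Schur $Q$-functions (compare~\cite{Pra}), which we carry out directly.

\begin{lemma}\label{lem:schur}
Let $\Phi\in\ZZ[a_1,\ldots,a_k]$ be homogeneous of degree $k$, with properties (1) and (2) of Proposition~\ref{prop:poly}. Then the coefficient of $a_1\cdots a_k$ is divisible by $2^{v_2(k!)}$.
\end{lemma}

\begin{proof}
Grade the ring $\ZZ[h_1,h_2,\ldots]$ by $\deg h_i=i$, and put $h_0=1$ and $H(t)=\sum h_it^i$. Since $\Phi$ is symmetric, there is a linear form $\lambda$ on the degree $k$ part that sends $h_{i_1}\cdots h_{i_k}$ to the coefficient of $a_1^{i_1}\cdots a_k^{i_k}$. We need to show that $2^{v_2(k!)}$ divides $\lambda(h_1^k)$.

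Property (2) says that $\lambda$ vanishes on the ideal generated by the coefficients of $H(t)H(-t)-1$. Let $\mathcal R$ be the quotient by this ideal, and let $\mathcal R_+$ be its part of positive degree. The coefficient of $t^{2i}$ gives the relation
\[
h_i^2=2(h_{i-1}h_{i+1}-h_{i-2}h_{i+2}+\cdots\pm h_{2i}).
\]
Hence the square of every element of $\mathcal R_+$ lies in $2\mathcal R_+$. Choose homogeneous elements $q_0=h_1,q_1,q_2,\ldots$ of $\mathcal R_+$ with $q_i^2=2q_{i+1}$. Then $h_1^{2^i}=2^{2^i-1}q_i$. Multiplying over the binary digits of $k$, we find that $h_1^k$ is divisible in $\mathcal R$ by $2^{k-s(k)}$, where $s(k)$ is the number of nonzero digits. By Legendre's formula, $k-s(k)=v_2(k!)$.
\end{proof}

\begin{theorem}\label{thm:codim}
If $g\geq16k^2+4k$, then $m_k(g)=2^{v_2(k!)}$.
\end{theorem}

\begin{proof}
The case $k=1$ is clear. For $k\geq2$, Proposition~\ref{prop:poly} and Lemma~\ref{lem:schur} show that $2^{v_2(k!)}$ divides $m_k(16k^2+4k)$, which divides $m_k(g)$ by Lemma~\ref{lem:limits}. Conversely, by Lemma~\ref{lem:upper} the number $m_k(g)$ divides $\gcd(k!,2^{g-k})=2^{v_2(k!)}$.
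\end{proof}

\end{document}
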